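\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\bD}{{\mathbf D}}
\newcommand{\rH}{{\rm H}}
\newcommand{\Fil}{{\rm Fil}}
\newcommand{\gr}{{\rm gr}}
\newcommand{\HT}{{\rm HT}}
\newcommand{\Ha}{{\rm Ha}}
\newcommand{\Res}{{\rm Res}}
\newcommand{\ho}{\hat{\otimes}}

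\begin{document}

\title{A crystalline Eichler--Shimura sequence\\ on the extended eigencurve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Let $p>2$ be a prime and $N\ge5$ an integer prime to $p$. Put $\Gamma=\Gamma_1(N)\cap\Gamma_0(p)$ and $G={\rm Gal}(\overline\Q_p/\Q_p)$. Write $Y\subset X$ for the open and the complete modular curve of level $\Gamma$ over $\Q_p$, and $\cT$ for the Tate module of the universal elliptic curve. The $p$-adic form of the Eichler--Shimura isomorphism reads as follows.

\begin{theorem}[\cite{Fa}]\label{thm:faltings}
For $n\ge0$ there is a Galois and Hecke equivariant decomposition
$$\rH^1\bigl(Y_{\overline\Q_p},{\rm Sym}^n\cT(1)\bigr)\otimes\C_p\cong
\rH^0(X_{\C_p},\omega^{n+2})\oplus\rH^1(X_{\C_p},\omega^{-n})(n+1).$$
The same holds at any deeper level.
\end{theorem}

We want to let the weight vary. Let $\cW$ be the analytic locus of ${\rm Spa}\,\Z_p[\![\Z_p^\times]\!]$, with universal character $\kappa$. Each component of $\cW$ is an open disk with coordinate $T=\kappa(1+p)-1$, together with a boundary point whose residue field is $\F_p(\!(T)\!)$. We use two kinds of affinoid $U={\rm Spa}(R)\subset\cW$, with $R=R_0[1/u]$.
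\begin{itemize}
\item $U$ is {\em interior} if it is a connected affinoid open of characteristic $0$. Then $R_0=R^\circ$ and $u=p$.
\item $U$ is a {\em boundary annulus} if $R_0=\Z_p[\![T]\!]\langle p/T^m\rangle$ and $u=T$, for some $m\ge1$.
\end{itemize}
An eigenvalue $\alpha$ of $U_p$ has slope $\le h$ if $|\alpha|\ge|u|^h$. We call $(U,h)$ a {\em slope datum} if slope $\le h$ decompositions exist over $U$ (see \S\ref{sec:dist}). Such data cover the extended eigencurve of \cite{AIP,JN}. A slope datum gives three finite projective $R$-modules:
\begin{itemize}
\item $H=\rH^1(\Gamma,\cD_\kappa(1))^{\le h}$, the overconvergent modular symbols, on which $G$ acts;
\item $M$, the overconvergent modular forms of weight $\kappa+2$ and slope $\le h$;
\item $S\subset M$, the cusp forms.
\end{itemize}
A subscript $k$ denotes the fibre at a closed point $k\in U$.

A weight $k$ is {\em classical} if $k(a)=a^n\psi(a)$ with $n=n_k\ge0$ an integer and $\psi$ of finite order. We then write $M_k^{\rm cl}\subset M_k$ for the classical forms. We call $k$ {\em critical} if moreover $n+1\le h\,v(u(k))$. The set $Z$ of critical weights in $U$ is finite, and it is empty for a boundary annulus with $m>h$.

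\bigskip\noindent
Andreatta, Iovita and Stevens \cite{AIS} constructed a map $\Psi\colon H\to M\ho\C_p$ over small disks near the centre of $\cW$. They proved that it yields a Hodge--Tate decomposition of $H_k\otimes\C_p$ for $k$ outside an unspecified finite set. The construction was extended to all weights of characteristic $0$ in \cite{CHJ} (for Shimura curves), \cite{AI} and \cite{RC}. Rodr\'iguez Camargo \cite{RC} identified the kernel near non-critical classical weights. Andreatta and Iovita \cite{AI} proved that $\Psi$ and a de Rham lift of it are surjective when $U$ is interior and $Z$ is empty. Hodge--Tate decompositions of the same nature for completed cohomology are due to Pan \cite{Pa} and Pilloni \cite{Pi}.

On the Galois side, crystalline periods and triangulations over the normalized eigencurve are provided by \cite{Ki,KPX,Li}, with graded pieces known up to unspecified line bundles. These were related to modular forms by Ohta \cite{Oh} in slope $0$ and by Loeffler and Zerbes \cite{LZ} near non-critical classical points. Bellovin \cite{Be2} proved that the Galois representations at boundary points are trianguline.

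Our aim is one exact sequence, with crystalline coefficients, which is valid at every weight, including the critical ones and those of characteristic $p$. Two more objects enter its statement.

The first is a period ring. Let $\varpi=[p^\flat]\in A_{\rm inf}$ and, completing $u$-adically, put
$$A_U^+=(R_0\otimes_{\Z_p}A_{\rm inf})\bigl[\tfrac\varpi u\bigr]^\wedge,\quad B_U^+=A_U^+\bigl[\tfrac1u\bigr],\quad
B_U=(R_0\otimes_{\Z_p}A_{\rm inf})\bigl[\tfrac\varpi u,\tfrac{u^p}\varpi\bigr]^\wedge\bigl[\tfrac1u\bigr].$$
For $U$ interior, $B_U^+=R\ho B^+_{\rm max}$, and this ring contains Fontaine's element $t$. In all cases $B_U^+$ carries a Frobenius $\varphi$ and a map $\theta\colon B_U^+\to(R_0\ho\cO_{\C_p})[1/u]$. The ring $B_U$ describes a fundamental domain for the Fargues--Fontaine curve over $U$.

The second is a modification of $S$. For classical $k$ put $k^*=k-2n-2$. Let $S_{k^*}$ be the space of overconvergent cusp forms of weight $k^*+2$ and $p$-adic slope $\le h\,v(u(k))-n-1$; it is zero unless $k\in Z$. With $\vartheta=q\,d/dq$, Coleman \cite{Co} showed that $\vartheta^{n+1}$ embeds $S_{k^*}$ in $S_k$. We define $S^\natural\subset S\otimes{\rm Frac}(R)$ to consist of the families whose only poles are simple poles at points $k\in Z$, with residue in $\vartheta^{n_k+1}S_{k^*}$.

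\begin{theorem}\label{thm:main}
Let $(U,h)$ be a slope datum. If $U$ is a boundary annulus, take $m$ large enough.

a) There is a unique $R$-linear, $G$-equivariant map $\Phi\colon H\to M\otimes_RB_U^+$ such that $\theta\circ\Phi$ specializes to $\Psi$ at every weight of characteristic $0$. It commutes with the Hecke operators and satisfies $\varphi\circ\Phi=U_p\circ\Phi$.

b) There is a canonical Galois and Hecke equivariant exact sequence
\begin{multline*}
0\to(S^\natural)^\vee\otimes_RB_U(\kappa+1)\to H\otimes_RB_U\stackrel{\Phi}{\longrightarrow}M\otimes_RB_U\\
\to\bigoplus_{k\in Z}\bigl(M_k/M_k^{\rm cl}\bigr)\otimes_RB_U/t^{n_k+1}\to0 .
\end{multline*}
If $U$ is a boundary annulus, then $S^\natural=S$ and the last term is zero, so the sequence stays exact modulo $p$.

c) The map $\ell\mapsto\ell\circ\Phi$ is an isomorphism $M^\vee\cong{\rm Hom}_{R[G]}(H,B_U^+)$.
\end{theorem}

Nothing is assumed about smoothness of the eigencurve or about the Galois representations. For interior $U$ the proof gives b) already for the $(\varphi,\Gamma)$-module of $H$. One consequence is that the exceptional weights of \cite{AIS} and \cite{AI} disappear once $\C_p$ is replaced by $B_{\rm cris}$.

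\begin{corollary}\label{cor:main}
Let $U$ be interior.

a) For every closed point $k\in U$, critical or not, there is an exact sequence
$$0\to(S^\natural)_k^\vee\otimes_{\Q_p}B_{\rm cris}(k+1)\to H_k\otimes_{\Q_p}B_{\rm cris}\to M_k\otimes_{\Q_p}B_{\rm cris}\to0 .$$

b) There is an exact sequence
$$0\to S^\vee\ho\C_p(\kappa+1)\to H\ho\C_p\stackrel\Psi\longrightarrow M\ho\C_p\to\bigoplus_{k\in Z}(M_k/M_k^{\rm cl})\otimes\C_p\to0 .$$
\end{corollary}

Part b) of the corollary is close to \cite{AI,Pa,RC}. The new content lies in Theorem \ref{thm:main}, above all at the critical weights and at the boundary. We claim no Galois equivariant splitting over $B_U$, and our argument at the boundary does not work for $p=2$.

\bigskip\noindent
The proof has three main steps. First, we define $\Phi$ by a $q$-expansion. Near the cusp $\infty$, a system $v$ of $p$-power roots of $q$ is an element of $\cT$, and the $j$-th coefficient of $\Phi(x)$ is the residue of $\int[v]^{-j}dx(v)$. The idea of expanding \'etale classes at a cusp, with coefficients in a period ring, comes from the Kirillov model of Colmez and Wang \cite{CW}.

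Second, we show that the kernel of $\Psi$ is orthogonal to the kernel of its analogue with compact supports. The reason is that classes in the two kernels vanish on two open sets which cover the modular curve. This uses the pairing of Kim and Bella\"iche \cite{Bel} and Buzzard's analytic continuation \cite{Bu}, which was applied to such classes in \cite{AI}. At a critical weight the inverse of the pairing has a simple pole, and its residue produces $t^{n+1}\vartheta^{n+1}$. This should be compared with the relation between $\vartheta^{n+1}$ and the Fontaine operator found by Pan and Jiang (see \cite{Ji}), and with \cite[\S6.4]{KPX}.

Third, at the boundary we make the orthogonality quantitative in weight two and level $Np^s$. The loss is $p^{1/(p-1)+o(1)}$ as $s\to\infty$. It is smaller than $p$, and this forces $\Phi$ to be surjective modulo $p$.

\bigskip\noindent
{\bf Notations.} We normalize $v(p)=1$ and $|p|=p^{-1}$ on $\C_p$. Weights are written additively. The twist $(\kappa)$ is by $\kappa$ composed with the cyclotomic character, and the cyclotomic character has Sen weight $1$. For interior $U$ we write $\nu\in R$ for the derivative of $\kappa$ at $1$. Thus $k$ is classical exactly when $\nu(k)=n\in\Z_{\ge0}$, and then $\pi=\nu-n$ is a local parameter at $k$. The levels $N=3,4$, allowed in \cite{AIS}, are direct summands of level $N^2$ by pull-back and trace.

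\section{Modular curves and period rings}

\subsection{The geometric set-up}

For $s\ge1$ let $Y_s\subset X_s$ be the curves of level $\Gamma_1(N)\cap\Gamma_0(p^s)$. Their points are pairs $(E,C_s)$, with a level structure $\mu_N\hookrightarrow E$ that we push forward along $p$-isogenies. Put $C_i=C_s[p^i]$ and $W_s(E,C_s)=(E/C_s,E[p^s]/C_s)$. From now on cohomology is geometric, that is, taken over $\C_p$.

We always use bases $(e_1,e_2)$ of $\cT$ in which $e_2$ generates $C_s$ modulo $p^s$. The correspondence $U_p$ sends $(E,C_s)$ to its quotients by the subgroups $C'\ne C_1$ of order $p$. It acts on coefficients through the dual isogeny $\cT(E/C')\to\cT(E)$, which is $\delta={\rm diag}(1,p)$ in suitable bases.

Fix a lift $\Ha$ of the Hasse invariant to $X_1(N)_{\Z_p}$. For $0\le w\le p^{-s}$ let $X(w)\subset X_s$ be the affinoid where $v(\Ha)\le w$ and $C_s$ is the canonical subgroup. It is stable under $U_p$. For $w>0$ let $X'(w)\subset X_s$ be the quasi-compact open obtained by removing the part of $X(w)$ where $v(\Ha)<w$. These two opens cover $X_s$ and meet in a union of circles.

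\begin{lemma}\label{lem:dyn}
If $w=p^{-b}$ with $b\ge s$, then $U_p^{2b}$ maps $W_s(X'(w))$ into $X(w)$.
\end{lemma}

\begin{proof}
The degrees $\deg(C_i/C_{i-1})$ of \cite{Far} do not increase with $i$. If the last one exceeds $1-w$, then each $C_i/C_{i-1}$ is canonical and $v(\Ha)=1-\deg C_1<w$. So the last one is at most $1-w$ on $X'(w)$. By duality, $\deg C_1\ge w$ on $W_s(X'(w))$.

By the Katz--Lubin theory \cite[\S3]{Bu}, $U_p$ replaces $d=\deg C_1$ by a number at least $\min\bigl(pd,\,1-(1-d)/p\bigr)$. After $b$ steps $d\ge1/p$, so $C_1$ is canonical. Now divide by a cyclic subgroup $C'$ of order $p^b$ disjoint from $C_1$. The quotient has $v(\Ha)\le p^{-b}$. Its canonical subgroup of level $b$ is $E[p^b]/C'$, which contains the image of $C_s$.
\end{proof}

\subsection{Sheaves on the pro-Kummer \'etale site}

Give $X_s$ the log structure of the cusps. Let $\cO^+\subset\cO$ be the completed structure sheaves of its pro-Kummer \'etale site, and $\cO_c^+\subset\cO_c$ the kernels of restriction to the cusps. The letter $\cI$ stands for $\cO$ or $\cO_c$. The cohomology of a local system on $Y_s$ maps to the cohomology of its tensor product with $\cO^+$. Likewise cohomology with compact supports maps to that of the tensor product with $\cO_c^+$.

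We use the following known facts \cite{Fa,DLLZ,LLZ,RC}. In them $\cL$ is a line bundle on an affinoid open $V\subset X_s$, and $\omega^2=\Omega^1(\log)$ by Kodaira--Spencer.

\begin{itemize}
\item[(P1)] $\rH^0(V,\cL\otimes\cO)=\rH^0(V,\cL)$ and $\rH^1(V,\cL\otimes\cO(1))=\rH^0(V,\cL\otimes\omega^2)$. The Kummer class of a unit $g$ corresponds to $d\log g$. With $\cO_c$ in place of $\cO$ one obtains the sections vanishing at the cusps.
\item[(P2)] For the Hodge--Tate sequence $0\to\omega^{-1}\otimes\cO(1)\to\cT\otimes\cO\stackrel{\HT}\longrightarrow\omega\otimes\cO\to0$, the connecting map
$\rH^0(V,\cL\otimes\omega\otimes\cI)\to\rH^1(V,\cL\otimes\omega^{-1}\otimes\cI(1))$ is bijective.
\item[(P3)] The map $\cO_{\C_p}=\rH^2_c(Y_s,\Z_p(1))\otimes\cO_{\C_p}\to\rH^2(X_s,\cO_c^+(1))$ is an almost isomorphism, and so is its analogue modulo any power of $p$.
\end{itemize}

\subsection{The rings $B_U^+$ and $B_U$}

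\begin{lemma}\label{lem:rings}
i) We have $B_U^+\subset B_U$, $\ pB_U\cap B_U^+=pB_U^+$ and $\bigcap_{a>0}\varpi^{-a}B_U^+=B_U^+$, where $a$ runs through $\Z[1/p]$.

ii) An element of $B_U$ which vanishes at infinitely many closed points of $U$ is zero. At a closed point with residue field $L$ of characteristic $0$, the fibre of $B_U^+$ embeds in $L\otimes B_{\rm dR}^+$. Moreover $B_U^G=R$.

iii) If $U$ is a boundary annulus, then $B_U/p$ has no non-zero proper $G$-stable ideal, and $(B_U/p)^G=\F_p(\!(T)\!)$.
\end{lemma}

\begin{proof}
Choose elements $f_i\in A_{\rm inf}$, one of them equal to $1$, which lift an $\F_p$-basis of $A_{\rm inf}/(p,\varpi)=\cO_{\C_p}/p$. They form a topological basis of $A_{\rm inf}$ over $\Z_p[\![\varpi]\!]$, and $p\in uR_0$. So each element of $B_U$ is uniquely a series
$$\sum_{i}\sum_{j\in\Z}r_{ij}(\varpi/u)^jf_i,\qquad r_{ij}\in R,\quad|r_{ij}|\max(1,|u|^{(p-1)j})\to0,$$
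and $B_U^+$ consists of the series without terms $j<0$. This gives the first two assertions of i) and the first assertion of ii).

The polar parts of such series, normed by $\sup|r_{ij}|$, form a module whose unit ball is free over $\cO_{\C_p}/p$ after reduction modulo $u$. No non-zero element of a free $\cO_{\C_p}/p$-module is killed by every $\varpi^a$. This proves the rest of i).

At a point of characteristic $0$ we have $|u|\ge|p|$, so the fibre of $B_U^+$ lies in $L\otimes B^+_{\rm max}\subset L\otimes B_{\rm dR}^+$. The fibre of $B_U$ is $L\otimes B_J$, where $B_J$ is the ring of \cite{FF} for an interval containing a zero of $t$. It embeds in $L\otimes B_{\rm dR}^+$ by a power of $\varphi^{-1}$, so its invariants are $L$. Hence all coefficients of an invariant series vanish, except that of $1$.

Finally $B_U/p$ is the ring of functions on the annulus $|p^\flat|\le|T|\le|p^\flat|^{1/p}$ over $\C_p^\flat$, and $(\C_p^\flat)^G=\F_p$. This gives the invariants. A non-zero ideal is generated by a unique monic polynomial with all its roots in the annulus. If the ideal is $G$-stable, this polynomial lies in $\F_p[T]$, so it is $1$.
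\end{proof}

\section{Analytic modular symbols}

\subsection{Distributions and slope decompositions}\label{sec:dist}

A function on $\cT_0=\Z_p^\times e_1+\Z_pe_2$, homogeneous of degree $\kappa$, is a function of $\xi\in\Z_p$ through $v=e_1+\xi e_2$. Let $\Delta$ be the difference of the Dirac measures at $1$ and at $0$. For $r<1$ close to $1$ put
$$\cD=\cD_\kappa=\Bigl\{\sum_{j\ge0}d_j\Delta^j\ \Big|\ d_j\in R,\ |d_j|r^j\to0\Bigr\}.$$
We call $d_0$ the {\em mass} of a distribution. By \cite{JN}, the Iwahori group $I$ acts continuously and isometrically on $\cD$, and $\delta$ acts compactly through $\Delta\mapsto(1+\Delta)^p-1$. Modulo a power of $u$ the unit ball is a union of finite $I$-modules. So the cohomology of $\Gamma$ with values in $\cD$ is continuous \'etale cohomology, and $G$ acts on it.

Since $Y_s(\C)$ retracts onto a finite graph, its cohomology and its cohomology with compact supports are computed by complexes $C^0\to C^1$ and $C_c^1\to C_c^2$. The terms are finite sums of copies of the coefficient module, and $U_p$ lifts to matrices with entries in $\Z[I\delta I]$. A slope datum is a pair $(U,h)$ for which these complexes, and the overconvergent forms of \cite{Co,AIP}, have slope $\le h$ decompositions. Given $h$, this holds for small neighbourhoods of any closed point. Put
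$$H=\rH^1(Y,\cD(1))^{\le h},\qquad H_c=\rH^1_c(Y,\cD(1))^{\le h}.$$

We recall some standard properties \cite{Co,AIP,JN}. The modules $H,H_c,M,S$ are finite projective and independent of the radii. The formation of $H$, $M$ and $S$ commutes with specialization; for $H$ this is because no distribution is translation invariant. The $q$-expansion at $\infty$ is bounded on $M$ and injective on every fibre $M_k$. The operator $U_p$ has slope $0$ on $M/S$.

We shall also use a simple remark. Over a field, an injective equivariant map of Banach coefficient modules with dense image induces an isomorphism on the slope $\le h$ parts of the complexes, since these parts are finite dimensional.

\begin{lemma}\label{lem:rank}
${\rm rk}\,H={\rm rk}\,M+{\rm rk}\,S$.
\end{lemma}

\begin{proof}
Let $F_M,F_S$ be the Fredholm series of $U_p$ on overconvergent forms and cusp forms. Let $F_H$ be the Fredholm series on $C^1$ divided by that on $C^0$. All three have coefficients in $\Z_p[\![\Z_p^\times]\!]$ \cite{AIP,JN}. At an integer weight $n\ge0$, the series $F_H$ and $F_MF_S$ have the same factor of slope $<n+1$, by the control theorems of Stevens and Coleman and the classical Eichler--Shimura isomorphism. So they are congruent modulo $p^{n+1}$. Apply this to $n+(p-1)p^i$ and let $i\to\infty$. We get $F_H=F_MF_S$ at every $n$, hence identically.
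\end{proof}

\subsection{The pairing}\label{sec:pairing}

For $v\in\cT_0(E)$ and $v'\in\cT_0(E/C_s)$, the Weil pairing of the image of $v$ with $v'$ generates $\Z_p(1)$. In suitable coordinates it is $1+p^s\xi\xi'$. Integrating $\kappa(1+p^s\xi\xi')$ gives a pairing $\cD\times W_s^*\cD\to R(\kappa)$. It converges for $r$ close to $1$, because the Mahler coefficients of $\kappa(1+p^s\xi)$ decay geometrically and $\binom{\xi\xi'}j$ is integer valued, of degree $j$ in each variable.

We write $[x,y]_s={\rm tr}(x\cup W_s^*y)$ for the resulting pairing between $\rH^1$ and $\rH^1_c$ of $Y_s$, and put
$$[\ ,\ ]=[\ ,\ ]_1\colon H\times H_c\to R(\kappa+1).$$
The adjoints of $T_\ell$ and $U_p$ are the same operators multiplied by tame diamond operators. On dual modules we let Hecke operators act by the transposes of their adjoints. Summing over the subgroups $C_s$ which contain a given $C_1$ shows that, for the restrictions of $x\in H$ and $y\in H_c$ to $Y_s$,
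\begin{equation}\label{eq:level}
[x,y]_s=[x,U_p^{s-1}y].
\end{equation}

Now let $U$ be interior. Choose $s\ge3$ so large that $\kappa(1+a)=\sum_j\binom\nu ja^j$ for $a\in p^{s-2}\Z_p$, with $\binom\nu jp^{(s-2)j}$ tending to $0$ in $R_0$. We define two Banach local systems on $Y_s$.
\begin{itemize}
\item $D$ consists of the functionals $\mu$ on homogeneous functions analytic on $|\xi|\le p$ such that $\mu((p\xi)^j)\to0$.
\item $A$ consists of the homogeneous functions of a linear form $l$ on $\cT$ which are analytic in $\eta=l(e_2)/l(e_1)$ on $|\eta|\le p^{1-s}$.
\end{itemize}
Restriction identifies $H$ and $H_c$ with $\rH^1(Y_s,D(1))^{\le h}$ and $\rH^1_c(Y_s,D(1))^{\le h}$. Indeed a power of $\delta$ maps $D$ to $\cD$, and $U_p^{s-1}$ lowers the level.

The substitution $\eta=p^s\xi$ pairs $D$ with $W_s^*A$, and $\delta$ maps the full dual of $W_s^*A$ into $D$. So by Poincar\'e duality $[\ ,\ ]_s$ is a perfect pairing between $H$ and $\rH_c^1(Y_s,A(1))^{\le h}$. It induces the previous pairing through the equivariant map
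$$\iota\colon D\to A,\qquad\iota(\mu)(l)=\int\kappa(l(v))\,d\mu(v)=\sum_j\binom\nu j\mu(\xi^j)\,\eta^j .$$
At a classical weight $k$ we also have the usual equivariant operators
$$\partial=(d/d\eta)^{n+1}\colon A_k\to A_{k^*}(n+1),\qquad\Theta\colon D_{k^*}(n+1)\to D_k,$$
where $\Theta$ is the transpose of $(d/d\xi)^{n+1}$. They satisfy $\partial U_p=p^{n+1}U_p\partial$ and $U_p\Theta=p^{n+1}\Theta U_p$. Modules of weight $k^*$ are always taken in slope $\le h-n-1$, as fibres over a small affinoid around $k^*$.

\begin{proposition}\label{prop:dual}
The pairing $[\ ,\ ]$ is non-degenerate. Let $H'\subset H_c\otimes{\rm Frac}(R)$ be the lattice dual to $H$.

a) If $U$ is a boundary annulus and $m$ is large, then $H'=H_c$.

b) If $U$ is interior, then $\iota$ identifies $H'$ with $\rH^1_c(Y_s,A(1))^{\le h}$, and $H'/H_c$ is supported on $Z$. Near $k\in Z$ we have $\pi H'\subset H_c$. For $y\in H'$, the image of $\pi y$ in $H_k$ is $\Theta(y^*)/\bigl(n!(n+1)!\bigr)$, where $y^*$ is the image of $\partial y_k$ under $H'_{k^*}=(H_c)_{k^*}\to H_{k^*}$.
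\end{proposition}

\begin{proof}
a) Choose adjoint lifts of $U_p$ and of its adjoint. It suffices to show that the slope $\le h$ parts of $C^\bullet$ and $C_c^{2-\bullet}$ are perfectly paired at the boundary point. A cochain of slope $\le h$ which is orthogonal to the opposite slope $\le h$ part is orthogonal to all cochains. So its components lie in the radical of the pairing on $\cD$. This radical is $I$-stable. Pairing with the Dirac measure at $0$ shows that it lies in $\Delta\cD$. In characteristic $p$, the operator $\delta^j$ sends $\Delta$ to $\Delta^{p^j}$, so it has norm at most $r^{p^j-1}$ on $\Delta\cD$. As $(I\delta I)^j\subset I\delta^jI$, the lift of $U_p$ has spectral radius $0$ on cochains with values in the radical. So the cochain is zero. This applies to both sides of the pairing.

b) At a non-classical weight $\iota$ is injective with dense image, so it is an isomorphism on the slope $\le h$ complexes. With (\ref{eq:level}) this gives non-degeneracy and the description of $H'$.

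Let $k$ be classical and localize $R$ at $k$. The map $\iota$ is diagonal, and $\binom\nu j$ is a unit for $j\le n$ and has a simple zero for $j>n$. If $y$ is a cochain of slope $\le h$ with values in $A$, all moments of $\pi\iota^{-1}y$ are therefore regular at $k$. Moments detect non-zero cochains in the fibre, so $\pi\iota^{-1}y$ is itself regular. For $j=i+n+1$ we have
$$\frac1\pi\binom\nu j\Big|_{\nu=n}=\frac{(-1)^in!\,i!}{j!},\qquad\binom{-n-2}i=\frac{(-1)^ij!}{i!\,(n+1)!},$$
while $\partial$ and $\Theta$ each contribute a factor $j!/i!$. Hence
$$\pi\iota^{-1}\equiv\frac{1}{n!(n+1)!}\,\Theta\circ\iota_{k^*}^{-1}\circ\partial\pmod\pi .$$
If $k\notin Z$, the right side vanishes because slopes are non-negative. Then $\iota^{-1}$ is regular at $k$.
\end{proof}

\section{The Hodge--Tate maps}

\subsection{The maps $\Psi$ and $\Psi'$}

In this section $U$ is interior and $s$ is as in \S\ref{sec:pairing}. Choose $w=p^{-b}$, with $b\ge s$, so small that $z=\HT(e_2)/\HT(e_1)$ satisfies $|z|\le p^{1-s}$ over $X(w)$. The modular sheaf $\omega^\kappa\ho\cO$ on $X(w)$ is locally generated by a symbol $\HT(e_1)^\kappa$, and there are maps
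$$D\to\omega^\kappa\ho\cO,\quad\mu\mapsto\mu\bigl(\kappa(1+z\xi)\bigr)\HT(e_1)^\kappa;\qquad
A\to\omega^\kappa\ho\cO,\quad f\mapsto f(z)\,\HT(e_1)^\kappa .$$
Restricting to $X(w)$ and applying (P1) gives Galois and Hecke equivariant maps
$$\Psi\colon H\to M\ho\C_p,\qquad\Psi'\colon H'\to S\ho\C_p ,$$
compatible with specialization \cite{AIS,AI,RC}. The first is the map of \cite{AIS}. The formula for $\iota$ shows that $\Psi'$ agrees on $H_c$ with the composite of $H_c\to H$ and $\Psi$.

At a classical weight, $\Psi_k$ factors through the cohomology of ${\rm Sym}^n\cT\otimes\psi$. The module $H_k$ surjects onto its slope $\le h$ part, since $Y_s$ has no $\rH^2$. So Theorem \ref{thm:faltings} gives
\begin{equation}\label{eq:image}
\Psi_k(H_k\otimes\C_p)=M_k^{\rm cl}\otimes\C_p .
\end{equation}

\subsection{The kernels are orthogonal}

Fix a closed point $k\in U$ and an embedding of its residue field in $\C_p$. In this subsection we extend scalars to $\C_p$ along it.

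\begin{proposition}\label{prop:orth}
Let $x\in H_k$ and $y\in H'_k$ satisfy $\Psi(x)=0$ and $\Psi'(y)=0$. If $k$ is classical, assume also that $\Psi'_{k^*}(\partial y)=0$. Then $[x,y]=0$.
\end{proposition}

\begin{proof}
The hypotheses are stable under $U_p^{\pm1}$, so by (\ref{eq:level}) it suffices to prove that $[x,y]_s=0$. Let $\cF$ be $D_k\ho\cO$ or $A_k\ho\cO_c$, and let $\cF^+$ be its unit ball.

Over $X(w)$ pass to the basis $(e_1,e_2-ze_1)$, whose second vector spans $\ker(\HT)$. Since $|z|\le p^{1-s}$, this substitution preserves $\cF^+$. In the new coordinates, let $\Fil^j\cF$ consist of the functionals killing $1,\xi,\dots,\xi^{j-1}$, respectively of the functions divisible by $\eta^j$. Two new bases differ by a triangular matrix, so this filtration is well defined. The torus element ${\rm diag}(a,d)$ acts on $\gr^j$ by $k(a)(d/a)^j$. Therefore
$$\gr^j\cF=\omega^{k-2j}\otimes\cI(j),$$
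and $\Psi,\Psi'$ are induced by the projections to $\gr^0$.

\medskip\noindent
{\em Claim 1. For every $j$, the restrictions of $x$ and $y$ to $X(w)$ come from $\rH^1(X(w),\Fil^j\cF(1))$.}

The unipotent element $e_1\mapsto e_1+ce_2$ acts on $\Fil^j/\Fil^{j+2}$ with off-diagonal entry $\lambda_jc$. For $D_k$ it acts by translation, so $\lambda_j=j+1$. For $A_k$ it sends $\eta^j$ to $\eta^j(1+c\eta)^{\nu(k)-j}$, so $\lambda_j=\nu(k)-j$. If $\lambda_j\ne0$, the extension $\Fil^j/\Fil^{j+2}$ is thus a twist of the Hodge--Tate sequence. By (P2), the connecting map $\rH^0(\gr^j)\to\rH^1(\gr^{j+1})$ is then surjective. So a class in $\rH^1(\Fil^j)$ which comes from $\Fil^{j+1}$ also comes from $\Fil^{j+2}$.

Both $x$ and $y$ come from $\Fil^1$, and we conclude by induction, except for $y$ when $k$ is classical. In that case the induction reaches $\Fil^{n+1}$. On $\Fil^{n+1}$, the composite of $\partial$ with the projection to $\gr^0$ in weight $k^*$ is $(n+1)!$ times the projection to $\gr^{n+1}$. The extra hypothesis thus lifts $y$ to $\Fil^{n+2}$, and the induction resumes.

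\medskip\noindent
{\em Claim 2. The operator $U_p$ on $\rH^1(X(w),\Fil^j\cF^+(1))$ is divisible by $p^j$.}

The dual isogeny respects $\ker(\HT)$, so it is still ${\rm diag}(1,p)$ in the new bases. It multiplies the $i$-th coordinate of $\cF^+$ by $p^i$, which proves the claim.

\medskip
Choose $\alpha\ne0$ in $\cO_{\C_p}$ and a polynomial $P$ over $\cO_{\C_p}$ such that $\alpha-U_pP(U_p)$ kills $x$ and $y$. Fix $j>2v(\alpha)$. After multiplication by a power of $p$, we may assume that $x$ and $y$ define classes in $\rH^1(X_s,\cF^+(1))$ which are killed by this operator, and whose restrictions to $X(w)$ come from $\Fil^j\cF^+$.

By Claim 2, for every $i$ the classes $\alpha^ix$ and $\alpha^iy$ vanish modulo $p^{ij}$ on $X(w)$. By Lemma \ref{lem:dyn}, the class $W_s^*(\alpha^{i+2b}y)=W_s^*U_p^{2b}P(U_p)^{2b}\alpha^iy$ vanishes modulo $p^{ij}$ on $X'(w)$. The two opens cover $X_s$, so the cup product of this class with $\alpha^ix$ vanishes modulo $p^{ij}$. By (P3),
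$$v([x,y]_s)+(2i+2b)v(\alpha)\ge ij .$$
Letting $i\to\infty$ gives $[x,y]_s=0$.
\end{proof}

The surjectivity of $\Psi_k$ in part a) below was proved by a different method in \cite{AI}.

\begin{corollary}\label{cor:HT}
a) If $k$ is not classical, then $\Psi_k$ and $\Psi'_k$ are surjective, and their kernels are exact annihilators of each other.

b) For every $k$, the Sen weights of $H_k$ are $0$ and $\nu(k)+1$, with multiplicities ${\rm rk}\,M$ and ${\rm rk}\,S$.

c) If $k$ is classical, then $(\Psi'_k,\Psi'_{k^*}\partial)\colon H'_k\to S_k\oplus S_{k^*}(n+1)$ is surjective, and $\dim{\rm Coker}\,\Psi_k\le\dim S_{k^*}$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:rank}, the two kernels in a) have dimensions at least ${\rm rk}\,S$ and ${\rm rk}\,M$. They are orthogonal, so both bounds are equalities. This proves a). It also proves b) for non-classical $k$, and hence for all $k$, because the Sen polynomial of $H$ has coefficients in $R$.

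Let $k$ be classical. Proposition \ref{prop:orth} gives $\dim\ker\Psi_k\le\dim S_k+\dim S_{k^*}$, which is the inequality in c). Decompose $H_k=H_0\oplus H_1$ and $H'_k=H'_0\oplus H'_1$ into the generalized eigenspaces of the Sen operator for $0$ and $n+1$. Then $H_0'$ is dual to $H_1$ and has dimension $\dim S_k$. For weight reasons $\Psi_k$ kills $H_1$, and $\Psi'_{k^*}\partial$ kills $H_0'$. By Proposition \ref{prop:orth}, $\Psi'_k$ is injective on $H'_0$, so it maps $H'_0$ onto $S_k$.

It remains to show that $H_1'$ maps onto $S_{k^*}(n+1)$. The map $\partial$ has dense image, and its kernel is $Q={\rm Sym}^n\cT\otimes\psi$. So the cokernel of $H_k'\to H'_{k^*}(n+1)$ embeds in $\rH^2_c(Y_s,Q(1))$. This group is zero or the trivial representation, so it has no part of weight $n+1$. Now apply a) to $k^*$.
\end{proof}

\section{The map $\Phi$}

\subsection{Expansions at the cusp}

Let $U$ be of either kind. For $a>0$ in $\Z[1/p]$, let $V\subset Y$ be the circle $|q|=|p|^a$ around the cusp $\infty$. Let $V_\infty$ be its perfectoid cover obtained by adjoining the $p$-power roots of $q$. On $V_\infty$ the Tate curve has the basis $e_1=q^\flat$, $e_2=\varepsilon=(1,\zeta_p,\dots)$. Here $\HT(e_2)=0$, and we fix signs so that $\HT(e_1)$ is the canonical differential.

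Let $\mathbb A$ be the $u$-adic completion of the pro-\'etale sheaf $A_U^+\otimes_{A_{\rm inf}}\mathbb A_{\rm inf}$ on $V$. Modulo $u$ it is a direct sum of copies of $\cO^+/p$. So it is almost acyclic on $V_\infty$, and its module of sections there is almost equal to
$$\widehat\bigoplus_{i\in\Z[1/p]}A_U^+\cdot\bigl([q^\flat]/\varpi^a\bigr)^i .$$
The generator $\varepsilon$ of ${\rm Gal}(V_\infty/V)=\Z_p(1)$ acts on the $i$-th summand by $[\varepsilon]^i$. Projection to the summand $i=0$ therefore defines a map
$$\Res\colon\rH^1(V,\mathbb A(1))\to\bigcap_{c>0}\varpi^{-c}A_U^+\subset B_U^+ ,$$
where the inclusion is Lemma \ref{lem:rings} i). This map commutes with $G$ and $\varphi$. By (P1), it becomes the residue of differential forms after applying $\theta$.

A vector $v=e_1+\xi e_2$ is a system of roots of $q$, with Teichm\"uller lift $[v]=[q^\flat][\varepsilon]^\xi$. For $j\ge0$ and $\mu=\sum d_i\Delta^i\in\cD$ put
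$$\sigma_j(\mu)=\int[v]^{-j}d\mu(v)=[q^\flat]^{-j}\sum_id_i\bigl([\varepsilon]^{-j}-1\bigr)^i .$$
The series converges, because $[\varepsilon]-1\in(p,\varpi)\subset uA_U^+$ and we may take $r\ge|u|$. The first expression does not involve the choice of $q^\flat$ or $\varepsilon$. So $\sigma_j$ is a $G$-equivariant map of sheaves from the unit ball of $\cD$ to $\varpi^{-aj}\mathbb A$. Define
$$c_j(x)=\Res\bigl(\sigma_j(x|_V)\bigr)\in\varpi^{-aj}B_U^+\qquad(x\in H).$$
The same construction applies to the closed annulus between two circles, compatibly with restriction. So $c_j(x)$ does not depend on $a$, and it lies in $B_U^+$ by Lemma \ref{lem:rings} i).

The maps $c_j\colon H\to B_U^+$ are $R$-linear, $G$-equivariant and compatible with specialization. Writing $a_j$ for the $j$-th coefficient of the $q$-expansion, we have
\begin{equation}\label{eq:cj}
\varphi\circ c_j=c_{pj},\qquad\theta\circ c_j=a_j\circ\Psi,\qquad c_j\circ\Theta=(-jt)^{n+1}c_j .
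\end{equation}
The first formula follows from $\varphi([v])=[v]^p$. The second holds at all weights of characteristic $0$: we have $\theta([v])=q$, and since $z=0$ the map $D\to\omega^\kappa\ho\cO$ is given by the mass. The third holds at classical weights, since $(d/d\xi)[\varepsilon]^{-j\xi}=-jt[\varepsilon]^{-j\xi}$.

\subsection{Proof of Theorem \ref{thm:main} a)}

\begin{lemma}\label{lem:unique}
Let $\lambda$ be an $R[G]$-linear map from $H$ or $H_c$ to $B_U^+$. If $\theta\circ\lambda$ vanishes at all weights of characteristic $0$, then $\lambda=0$. Also, every $R[G]$-linear map $R(\kappa+1)\to B_U^+$ is zero.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:rings} ii) we may specialize at a point $k$ of characteristic $0$ with $\nu(k)\notin\Z$, and take values in $L\otimes B_{\rm dR}^+$. The leading term of a non-zero map is an equivariant map to $L\otimes\C_p(i)$ for an integer $i\ge0$, with $i>0$ in the case of $\lambda$. But the Sen weights of the source are $0$ and $\nu(k)+1$ in the first case, by Corollary \ref{cor:HT} b) and duality, and $\nu(k)+1$ in the second.
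\end{proof}

The $q$-expansion is injective on every fibre. So for all large $d$, the map $(a_0,\dots,a_d)$ identifies $M$ with a direct summand of $R^{d+1}$. By (\ref{eq:cj}) and the lemma, every $R$-linear relation among the $a_j$ on $M$ also holds among the $c_j$. Hence there is a unique element $\Phi(x)\in M\otimes B_U^+$ with expansion
$$\Phi(x)=\sum_{j\ge0}c_j(x)q^j .$$
By (\ref{eq:cj}), $\Phi$ lifts $\Psi$ and $\varphi\circ\Phi=U_p\circ\Phi$. Uniqueness and Hecke equivariance follow from the lemma. This proves Theorem \ref{thm:main} a). \qed

\medskip
The same argument shows that $\Phi$ sends the image of $H_c$ into $S\otimes B_U^+$. Extending scalars to ${\rm Frac}(R)$, we obtain a map $\Phi'$ on $H'$ which lifts $\Psi'$. By Proposition \ref{prop:dual} and (\ref{eq:cj}), its only poles are simple poles at points $k\in Z$, where
\begin{equation}\label{eq:residue}
\pi\,\Phi'(y)\equiv\frac{(-t)^{n+1}}{n!(n+1)!}\;\vartheta^{n+1}\Phi'_{k^*}(\partial y_k)\pmod\pi .
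\end{equation}
Thus $\Phi'$ maps $H'$ to $S^\natural\otimes B_U^+$. Its transpose
$$\Phi'^\vee\colon(S^\natural)^\vee(\kappa+1)\to H\otimes B_U^+$$
is the first map of Theorem \ref{thm:main} b). Lemma \ref{lem:unique} gives
\begin{equation}\label{eq:complex}
\Phi\circ\Phi'^\vee=0 .
\end{equation}

\section{An estimate in weight two}

Let $\psi$ be a character of conductor $p^s$, and $\cL_\psi$ the associated local system of free $\cO_{\C_p}$-modules of rank one on $Y_s$. We again write $\Psi$ for the Hodge--Tate map from $\rH^1(Y_s,\cL_\psi(1))$ or $\rH^1_c(Y_s,\cL_\psi(1))$ to classical forms of weight two. Since $W_s^*\cL_\psi\cong\cL_\psi^{-1}$, the pairing $[\ ,\ ]_s$ is defined on these groups, in either order. In this section
$$w=p^{-4s},\qquad d=(p-1)p^{s-1},$$
and $s\to\infty$ with $N$ and $p$ fixed. Note that $\omega$ has degree $O(p^s)$ on $X_s$.

\begin{lemma}\label{lem:growth}
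Let $F$ be a rational function on $X_s$ without poles on $X(w)$. Then $|F|_{X(w)}\le p^{w\deg F}\sup_j|a_j(F)|$.
\end{lemma}

\begin{proof}
The reduction of $X(0)$ is smooth and connected, so $|F|_{X(0)}=\sup_j|a_j(F)|$. The rest of $X(w)$ is a union of annuli of modulus $w$. Along the skeleton of each, $\log_p|F|$ is piecewise linear. Its slopes are, up to sign, degrees of $F$ on subannuli, so they are bounded by $\deg F$.
\end{proof}

\begin{lemma}\label{lem:torsion}
The torsion of $\rH^1(X(w),\cL_\psi^{\pm1}\otimes\cI^+)$ is killed by an element $\beta\in\cO_{\C_p}$ with $v(\beta)\le\frac1{p-1}+o(1)$.
\end{lemma}

\begin{proof}
We first replace $\cL_\psi^{\pm1}$ by a power of $\omega$. Let $\chi$ be $\psi$ or $\psi^{-1}$. Choose $3\le c\le p+1$ such that $a\mapsto a^c\chi(a)$ is trivial on $\mu_{p-1}$. Let $E$ be the Eisenstein series of weight $c$ and character $\chi$ with constant term $1$ at $\infty$, that is
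$$E=1+\frac2{L(1-c,\chi)}\sum_{j\ge1}\sum_{a\mid j}\chi(a)a^{c-1}q^j .$$
The pole of the $p$-adic zeta function gives $|L(1-c,\chi)|>1$. As the coefficients lie in $\Q_p(\psi)$, the non-constant ones have valuation at least $p^{-s}$. The function $E^d\,\Ha^{-cd/(p-1)}-1$ has degree $O(p^{2s})$. By Lemma \ref{lem:growth} it has norm $<1$ on $X(w)$ for $s$ large. Hence $p^{-2w}\le|E|\le1$ on $X(w)$. For the appropriate $\chi$, multiplication by $E$ and by $p^{2w}E^{-1}$ gives maps in both directions between $\cL_\psi^{\pm1}\otimes\cI^+$ and $\omega^c\otimes\cI^+$, with composite $p^{2w}$. So it suffices to treat $\omega^c\otimes\cI^+$.

Let $\mathfrak X(w)$ be the formal model of $X(w)$ defined by $\tau'\cdot\Ha=p^w$ in the total space of $\omega^{1-p}$ over $X_1(N)$, where $\tau'$ is the tautological section. It is semistable, because the Hasse invariant has simple zeros. Cover it by affine opens which trivialize $\omega$ and are \'etale over a torus, a log disk or a standard node. On each, our cohomology is almost that of the associated perfectoid toric tower. The sections over this tower are a completed direct sum of torsion-free eigenspaces, on which a generator of the Galois group acts by roots of unity $\zeta$. The eigenspace $\zeta=1$ contributes no torsion, and otherwise $\zeta-1$ divides $\zeta_p-1$.

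So $p^w(\zeta_p-1)$ times a torsion class is locally zero on $\mathfrak X(w)$. It therefore comes from $\rH^1(\mathfrak X(w),\omega^c)$, or from $\rH^1(\mathfrak X(w),\omega^c(-{\rm cusps}))$ if $\cI=\cO_c$. Both groups vanish. Indeed the direct image of the structure sheaf of $\mathfrak X(w)$ on $X_1(N)$ is a quotient of $\widehat\bigoplus_{i\ge0}\omega^{(p-1)i}$. On $X_1(N)$ modulo any power of $p$, the sheaves $\omega^j$ and $\omega^j(-{\rm cusps})$ have no $\rH^1$ for $j\ge3$.
\end{proof}

\begin{proposition}\label{prop:estimate}
Let $x\in\rH^1(Y_s,\cL_\psi(1))[1/p]$ and $y\in\rH_c^1(Y_s,\cL_\psi(1))$. Assume that $\Psi(x)$ has integral $q$-expansion at $\infty$ and that $\Psi(y)=0$. Then
$$v\bigl([x,U_p^{8s}y]_s\bigr)\ge-\frac1{p-1}-o(1).$$
The same holds with $\rH^1$ and $\rH^1_c$ exchanged.
\end{proposition}

\begin{proof}
Put $y'=W_s^*U_p^{8s}y$. By functoriality $\Psi(y')=0$. By (P1), $y$ and $y'$ define torsion classes on $X(w)$, so both are killed there by the element $\beta$ of Lemma \ref{lem:torsion}. Since $\beta y$ vanishes on $X(w)$, Lemma \ref{lem:dyn} shows that $\beta y'$ vanishes on $X'(w)$ as well. So $\beta y'$ is the Mayer--Vietoris boundary of a section
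$$g\in\rH^0\bigl(X(w)\cap X'(w),\cL_\psi^{-1}\otimes\cO^+\bigr),$$
and $x\cup\beta y'$ is, up to sign, the boundary of $gx\in\rH^1(X(w)\cap X'(w),\cO(1))$.

Apply Lemma \ref{lem:growth} to $\Psi(x)^d\,\Ha^{-2d/(p-1)}$, which has degree $O(dp^s)$. We get $|\Psi(x)|\le p^{o(1)}$ on $X(w)$. Each component of $X(w)\cap X'(w)$ is a circle $v(\tau)=w$, where $\tau$ is a parameter of a supersingular disk and $d\tau$ is an integral generator of $\omega^2$. There $g\Psi(x)=F\,d\log\tau$ with $|F|\le p^{o(1)}$. By (P1), $gx$ is $F$ times the Kummer class of $\tau$, which is an integral class. So $x\cup\beta y'$ is integral up to a factor $p^{o(1)}$, and (P3) gives the estimate. The argument is symmetric in $\cO$ and $\cO_c$.
\end{proof}

\section{The Eichler--Shimura sequence}

\subsection{Proof of Theorem \ref{thm:main} b) at the boundary}

Take $m>h$ so large that $H'=H_c$. Then $S^\natural=S$. By (\ref{eq:complex}) and Lemma \ref{lem:rank}, it is enough to prove that
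$$\Phi\colon H\otimes B_U\to M\otimes B_U\quad\text{and}\quad\Phi'\colon H_c\otimes B_U\to S\otimes B_U$$
are surjective. It suffices to do so modulo $p$. Indeed, a lift of a right inverse modulo $p$ gives a composite of the form $1+pF$. Since $p\in T^mR_0$, this becomes invertible when $m$ is increased.

Suppose that $\Phi$ is not surjective modulo $p$. By Lemma \ref{lem:rings} iii), every $G$-stable submodule of $M\otimes B_U/p$ is spanned by a subspace of $M/p$. So, after increasing $m$, there are $\ell\in M^\vee$ and $f\in M$ with
$$\ell(f)=1,\qquad\ell\,\Phi(H)\subset pB_U\cap B_U^+=pB_U^+ .$$
By duality $\theta\ell\Phi=[\ \cdot\ ,y]$ for some $y\in p\,H_c\otimes_R(R_0\ho\cO_{\C_p})[1/T]$.

Specialize at a character $\psi\in U(\C_p)$ of conductor $p^s$. This weight is not critical, so by Corollary \ref{cor:HT} c) there is $x\in H_\psi\otimes\C_p$ with $\Psi(x)=f_\psi$. Then $[x,y_\psi]=1$. The transpose of (\ref{eq:complex}) gives $\Psi'(y_\psi)=0$.

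Let $\rho$ be restriction to $Y_s$ followed by the mass $\cD_\psi\to\cL_\psi[1/p]$. It preserves integral classes and is compatible with $U_p$, $\Psi$ and $[\ ,\ ]_s$. Put $y_s=\rho(U_p^{1-9s}y_\psi)$. By (\ref{eq:level}),
$$[\rho(x),U_p^{8s}y_s]_s=1 .$$

Fix a finitely generated $R_0$-lattice of integral classes in $H_c$. There is a constant $c$ such that $T^cU_p^{-1}$ preserves it. Since $v(T(\psi))=1/(p^{s-2}(p-1))$, we have $s\cdot v(T(\psi))\to0$. Hence $y_s$ is an integral class multiplied by a scalar of valuation at least $1-o(1)$. Similarly the coefficients of $f_\psi$ have valuation at least $-o(1)$. Proposition \ref{prop:estimate} now gives
$$0\ge1-\frac1{p-1}-o(1),$$
which is false for large $s$, because $p>2$. So $\Phi$ is surjective. The argument for $\Phi'$ is the same, with $H$ and $H_c$ exchanged. \qed

\subsection{Proof of Theorem \ref{thm:main} b) in the interior}

For $j$ large, let $\cR$ be the affinoid algebra of the product of $U$ with the closed annulus whose radii are $|\zeta_{p^{j-1}}-1|$ and $|\zeta_{p^j}-1|$. It is regular of dimension two. Evaluation at $[\varepsilon]-1$ followed by $\varphi^{-j}$ maps it to $B_U$. For $V=H$ or $H'$, the $(\varphi,\Gamma)$-module of \cite{BC} gives a projective $\cR$-module $\bD(V)$ with $\bD(V)\otimes B_U=V\otimes B_U$. It carries a semilinear action of $\Gamma_{\rm cyc}={\rm Gal}(\Q_p(\mu_{p^\infty})/\Q_p)$.

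We use Bellovin's theorem \cite{Be1} that $D_{\rm cris}(V)=D^\dagger_{\rm rig}(V)[1/t]^{\Gamma_{\rm cyc}}$ for families over an affinoid algebra. It shows that $\Phi$ and $\Phi'$ come from equivariant maps
$$\Phi\colon\bD(H)\to M\otimes\cR,\qquad\Phi'\colon\bD(H')\to S^\natural\otimes\cR .$$
These have no poles at the zeros of $t$, because $\varphi^{-i}\Phi=U_p^{-i}\Phi$ has coefficients in $B_U^+$ for every $i$, and likewise for $\Phi'$. For the same reason, at each zero of $t$ they become $\Psi$ and $\Psi'$ over $\C_p$, up to a power of $U_p$.

We shall use the following remark. Let $Q$ be a finite $\cR$-module with a semilinear action of $\Gamma_{\rm cyc}$, and $k\in U$ a closed point. Then
$$(\ast)\qquad Q_k/tQ_k=0\quad\Longrightarrow\quad Q_k=0 .$$
Indeed the support of $Q_k$ in the annulus is then finite and stable under $\Gamma_{\rm cyc}$. It thus consists of zeros of $t$, so it is empty.

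Every maximal ideal of $\cR$ lies over a closed point $k\in U$. If $k\notin Z$, then $(\ast)$ and Corollary \ref{cor:HT} show that $\Phi$ and $\Phi'$ are surjective above $k$. Exactness there follows from (\ref{eq:complex}) and Lemma \ref{lem:rank}. So let $k\in Z$. Shrink $U$ so that $Z=\{k\}$, the function $\pi$ vanishes only at $k$, and $S$ has a basis adapted to $\vartheta^{n+1}S_{k^*}\subset S_k$. Put $e=\dim S_{k^*}$ and
$$\cN=S\otimes\cR+t^{n+1}S^\natural\otimes\cR\ \cong\ \cR^{{\rm rk}\,S-e}\oplus(\pi,t^{n+1})^{\oplus e}.$$

\medskip\noindent
{\em Claim 1. The image of $\Phi'$ is $\cN$.}

It lies in $\cN$ by (\ref{eq:residue}). We have
$$\cN/(\pi,t)\cN=\bigl(S_k\oplus\pi^{-1}t^{n+1}\vartheta^{n+1}S_{k^*}\bigr)\otimes\cR/(\pi,t).$$
By (\ref{eq:residue}) again, the two components of the map induced by $\Phi'$ are $\Psi'_k$ and $\Psi'_{k^*}\partial$, up to automorphisms. The claim follows from Corollary \ref{cor:HT} c) and $(\ast)$.

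\medskip\noindent
{\em Claim 2. The cokernel of $\Phi$ is killed by $\pi$.}

Since $\pi H'\subset H_c$, the image of $\Phi$ contains $\pi\cN\supset\pi S\otimes\cR$. By $(\ast)$ and Corollary \ref{cor:HT} for $h=0$, it also contains the slope $0$ part of $M\otimes\cR$. The claim follows, because $M/S$ has slope $0$.

\medskip
The module $\cN$ has projective dimension at most one, so $\cK=\ker\Phi'$ is projective. Its rank is ${\rm rk}\,M$. Dualize $0\to\cK\to\bD(H')\to\cN\to0$ and twist by $\kappa+1$. Computing ${\rm Ext}^1(\cN,\cR)$ with the Koszul complex, we obtain an exact sequence of $\cR$-modules
$$0\to(S^\natural)^\vee\otimes\cR(\kappa+1)\to\bD(H)\to\cK^\vee(\kappa+1)\to\bigl(\cR/(\pi,t^{n+1})\bigr)^{\oplus e}\to0 .$$
By (\ref{eq:complex}), $\Phi$ kills the first term. The last term is supported in codimension two. So $\Phi$ extends uniquely to an equivariant map
$$\gamma\colon\cK^\vee(\kappa+1)\to M\otimes\cR$$
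between projective modules of the same rank.

\medskip\noindent
{\em Claim 3. The map $\gamma$ is an isomorphism.}

Localize $\cR/t$ at a point above $k$. This gives a discrete valuation ring with uniformizer $\pi$. Over it, the cokernel of $\Phi$ has length at most $e$, by Claim 2 and Corollary \ref{cor:HT} c). In particular $\gamma$ has torsion cokernel over this ring, so it is injective. The exact sequence above then gives
$${\rm length}\,{\rm Coker}\,\Phi=e+{\rm length}\,{\rm Coker}\,\gamma .$$
Hence $\gamma$ is surjective modulo $t$. By $(\ast)$ it is surjective, and so bijective.

\medskip
We have found the kernel of $\Phi$, and shown that its cokernel is free of rank $e$ over $\cR/(\pi,t^{n+1})$. Reducing modulo $t$ and using (\ref{eq:image}) gives $e=\dim M_k/M_k^{\rm cl}$.

The map $H_k\to(M_k/M_k^{\rm cl})\otimes B_{\rm dR}^+$ induced by $\Phi$ is divisible by $t$, by (\ref{eq:image}). The Sen weights of $H_k$ are $0$ and $n+1$, so its leading term can only occur in degree $n+1$. Thus it is divisible by $t^{n+1}$. Since $M_k^{\rm cl}$ is $U_p$-stable, this holds at every zero of $t$. We obtain a surjection
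$${\rm Coker}\,\Phi\to(M_k/M_k^{\rm cl})\otimes_R\cR/t^{n+1}$$
between free $\cR/(\pi,t^{n+1})$-modules of rank $e$. It is an isomorphism.

This proves exactness over $\cR$. The first three terms form a projective resolution of the fourth, and $(\pi,t)$ is a regular sequence in $B_U$. So the sequence remains exact over $B_U$. \qed

\subsection{Crystalline periods}

\noindent{\bf Proof of Theorem \ref{thm:main} c).}
By b), the cokernel of $\Phi$ is killed by some non-zero $g\in R$. So $\ell\mapsto\ell\circ\Phi$ is injective. Let $\lambda\in{\rm Hom}_{R[G]}(H,B_U^+)$. By Lemma \ref{lem:unique} we have $\lambda\circ\Phi'^\vee=0$, so by b) the map $\lambda$ factors through the image of $\Phi$. Hence $g\lambda=\ell\circ\Phi$ for some $\ell\in M^\vee\otimes B_U^G=M^\vee$. If $\ell/g$ had a pole at a closed point $k$, a non-zero linear form on $M_k$ would kill the image of $\Phi_k$. This contradicts b), which says that the cokernel of $\Phi_k$ is zero or killed by a power of $t$. So $\ell/g\in M^\vee$. \qed

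\bigskip\noindent{\bf Proof of Corollary \ref{cor:main}.}
a) The map $\Phi_k=U_p^{-1}\varphi\Phi_k$ has coefficients in $\varphi(B_{\rm max}^+)\subset B_{\rm cris}^+$. Write it as a matrix using $\Q_p$-bases. By Theorem \ref{thm:main} b), its maximal minors are not all zero. They span a $G$-stable space, on which $\varphi$ acts by $\alpha=\det_{\Q_p}(U_p|M_k)$.

There is a unit of $B_{\rm cris}$ with Frobenius eigenvalue $\alpha$ which spans a $G$-stable line, namely a power of $t$ times an element of $W(\overline\F_p)^\times$. After division by it, the minors generate a non-zero $G$-stable ideal of $B_{\rm cris}^{\varphi=1}$. The only such ideal is the unit ideal \cite[\S10.1]{FF}. So $\Phi_k$ is surjective over $B_{\rm cris}$.

The same argument applies to $\Phi'_k\colon H'_k\to(S^\natural)_k\otimes B_{\rm cris}^+$, because $\cN[1/t]=S^\natural\otimes\cR[1/t]$. Exactness now follows from (\ref{eq:complex}) and Lemma \ref{lem:rank}.

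b) Applying $\theta$ to Theorem \ref{thm:main} b) gives the cokernel of $\Psi$. The image of $\Phi'$ is $S\otimes\cR$ away from $Z$ and $\cN$ near $Z$, so $\Psi'\colon H'\ho\C_p\to S\ho\C_p$ is surjective. Its transpose embeds $S^\vee\ho\C_p(\kappa+1)$ as a direct summand of $H\ho\C_p$. This summand lies in $\ker\Psi$ by (\ref{eq:complex}) and has the same rank, so it equals $\ker\Psi$. \qed

\end{document}
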